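\documentclass[aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title{FPU $\beta$ model: Sound Waves, Divergent Conductivity and Boundary Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove lower bounds on the thermal conductivity of the FPU $\beta$ model at fixed anharmonicity and any temperature. When neighbors also exchange momenta, at any positive rate, the Green--Kubo conductivity grows at least as $L^{5/12}$ and at most as $L^{1/2}$. This excludes the exponents $1/3$, $0.37$ and $2/5$ for that dynamics. For the same chain between thermostats, the conductivity and the length that sets the boundary jumps grow at least as $L^{1/4}$. For the purely Hamiltonian chain we obtain an explicit lower bound, behaving as $0.204/T$ at low and $0.998\,T^{1/4}$ at high temperature, and show that the conductivity and the viscosity cannot both be finite.
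\end{abstract}
\maketitle

Unpinned oscillator chains are generally believed to have no bulk thermal conductivity, and the FPU $\beta$ chain is the standard example \cite{llp}. Aoki and Kusnezov \cite{ak} mapped its conductivity numerically. They found $\kappa\simeq1.2L^\delta/T$ at low and $\kappa\simeq2L^\delta T^{1/4}$ at high temperature, with $\delta=0.37(3)$, and tied the temperature jumps at the thermostats to the mean free path. The exponent has been debated since. Generic chains are predicted to have $\delta=1/3$ \cite{nr}. For the $\beta$ model, kinetic theory gives $2/5$ \cite{kin}, as do the largest simulations \cite{review}, while nonlinear fluctuating hydrodynamics gives $1/2$ \cite{nfh}.

To our knowledge the divergence itself has not been proved, even after adding random collisions that respect the conservation laws. With such collisions the harmonic chain has $\delta=1/2$ \cite{bbo,ko}, and there are limit theorems for an anharmonicity that vanishes with the scale \cite{ho}. At fixed anharmonicity, Basile, Bernardin and Olla \cite{bbo} obtained only the upper bound $\delta\le1/2$, for convex potentials with bounded second derivative. The bound $\delta\ge1/4$ of Bernardin and Gon\c calves \cite{bg} concerns a different model, with exponential interactions. Doyon's bounds on superdiffusion \cite{doyon} assume clustering properties of the dynamical correlations.

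We will prove, with no assumption on the dynamics, that the FPU $\beta$ chain with arbitrarily rare collisions has a Green--Kubo exponent of at least $5/12$, Eq.~(\ref{main}). We also prove that the steady state conductivity diverges, and bound the boundary jumps, Eqs.~(\ref{open}) and (\ref{jump}). The results without collisions, Eqs.~(\ref{explicit}) and (\ref{ham1})--(\ref{ham3}), are derived first. All of them come from estimating how long the heat carried by long sound waves survives.

We use the dimensionless Hamiltonian of \cite{ak}, $H=\sum_x[p_x^2/2+V(r_x)]$, with $r_x=q_{x+1}-q_x$ and $V(r)=r^2/2+r^4/4$. Averages $\langle\cdot\rangle$ are taken in the zero pressure Gibbs state at temperature $T$, in which all $p_x,r_x$ are independent, and $\|U\|^2=\langle|U|^2\rangle$. Write
\[
f_x=V'(r_x),\qquad \theta_x=p_x^2-T,\qquad e_x=\tfrac12\theta_x+V(r_x)-\langle V\rangle,\qquad j_x=-p_{x+1}f_x .
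\]
If $A$ is the time derivative along Hamilton's equations, then
\begin{equation}\label{eom}
Ap_x=f_x-f_{x-1},\qquad Ar_x=p_{x+1}-p_x,\qquad Ae_x=j_{x-1}-j_x .
\end{equation}
We consider a ring of $L$ sites, and an open chain with free ends and variables $p_1,\dots,p_L$, $r_1,\dots,r_{L-1}$. On the open chain, a centered function of a variable that does not exist stands for zero. The first and third relations in (\ref{eom}) then hold for every $x$.

The collisions are exchanges $\sigma_x$ of $p_x$ and $p_{x+1}$, at rate $\gamma\ge0$. They conserve energy, momentum and length. The open chain also has Langevin thermostats of strength $\gamma_b>0$. The generator is ${\cal L}=A+S$, with
\[
S=\gamma\sum_x(\sigma_x-1)+\gamma_b\sum_{x=1,L}\big(T\partial_{p_x}^2-p_x\partial_{p_x}\big),
\]
where the last sum is absent on the ring. In the Gibbs state $A$ is antisymmetric and $S$ is symmetric. With $J=\sum_xj_x$, the conductivity is
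\begin{equation}\label{gk}
\kappa(L,\lambda)=\frac1{T^2L}\int_0^\infty dt\,e^{-\lambda t}\langle J(t)J(0)\rangle=\frac{\langle J(\lambda-{\cal L})^{-1}J\rangle}{T^2L}.
\end{equation}
On the ring we put $\kappa(\lambda)=\liminf_{L\to\infty}\kappa(L,\lambda)$. The Green--Kubo conductivity at size $L$ is defined, as usual, by taking $1/\lambda$ to be the transit time of sound. On the open chain $\kappa(L,0)$ gives the steady heat flow, as we show at the end. Below, $c$ and $C$ are positive constants which may depend on $T,\gamma,\gamma_b$, but not on $L$, $\lambda$ or the auxiliary scales.

Our starting point is the resolvent inequality used for stochastic models in \cite{lqsy,bg}. Let $\|U\|_\pm^2=\langle U(\lambda-S)^{\pm1}U\rangle$ and $\Psi=(\lambda-{\cal L})^{-1}J$. Then $\|\Psi\|_+^2=\langle J\Psi\rangle$ and $\langle JF\rangle=\langle\Psi(\lambda-S+A)F\rangle$. Since $\langle FAF\rangle=0$, the Cauchy--Schwarz inequality gives, for any test function $F$,
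\begin{equation}\label{var}
\frac{\langle JF\rangle^2}{\|F\|_+^2+\|AF\|_-^2}\ \le\ T^2L\,\kappa(L,\lambda)\ \le\ \|J\|_-^2 .
\end{equation}
Following the idea of quadratic charges \cite{prosen,doyon}, we begin with
\[
F_0=\sum_{x,z}\phi_z\,p_xr_{x+z},\qquad \phi_z=\phi_{-1-z},\qquad\phi_0=1 .
\]
Since $\langle rf\rangle=T$, the overlap $\langle JF_0\rangle$ is $-T^2$ per bond. Define
\[
c_s^2=\frac T{\langle r^2\rangle},\qquad \hat f=f-c_s^2r,\qquad w_z=\phi_z-\phi_{z-1},\qquad W_x=\sum_zw_zr_{x+z}.
\]
Here $c_s$ is the speed of sound, and the nonlinear stress $\hat f$ satisfies $\langle r\hat f\rangle=0$. As $w$ is odd, the sums $\sum w_zp_xp_{x+z}$ and $\sum w_zr_xr_{x+z}$ vanish. Summation by parts leaves
\begin{equation}\label{AF}
AF_0=\sum_x\hat f_xW_x+\Big\{p_L\sum_x\phi_{L-x}p_x-p_1\sum_x\phi_{-x}p_x\Big\},
\end{equation}
where the term in braces occurs only on the open chain.

Consider first the Hamiltonian ring, $S=0$. Let $v^2=\langle\hat f^2\rangle/T=\langle V''\rangle-c_s^2$. For finitely supported $\phi$ and large $L$ we have $\|F_0\|^2=LT\langle r^2\rangle\sum\phi_z^2$ and $\|AF_0\|^2=LT\langle r^2\rangle v^2\sum w_z^2$. Hence $\kappa(\lambda)\ge c_s^2/(\lambda\sum\phi_z^2+v^2\lambda^{-1}\sum w_z^2)$, and this extends to square summable $\phi$. For $\phi_z=[(1-a)/(1+a)]^z$, $z\ge0$, the denominator is $\lambda(1+a)^2/(2a)+2v^2a/\lambda$. Taking $a=\lambda/\sqrt{\lambda^2+4v^2}$ we find, for all $T$ and $\lambda$,
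\begin{equation}\label{explicit}
\kappa(\lambda)\ \ge\ \frac{c_s^2}{\lambda+\sqrt{\lambda^2+4v^2}}\qquad(\gamma=0).
\end{equation}
At low temperature $\langle r^2\rangle=T-3T^2+24T^3+O(T^4)$, so $v^2\simeq6T^2$. At high temperature $\langle r^2\rangle\simeq s\sqrt T$, with $s=2\Gamma(3/4)/\Gamma(1/4)$. Consequently
\begin{equation}\label{temp}
\liminf_{\lambda\to0}\kappa(\lambda)\ \ge\ \frac{c_s^2}{2v}\simeq
\begin{cases}
(2\sqrt6\,T)^{-1}=0.204\ldots\,T^{-1}&(T\to0),\\[2pt]
(12s^3-4s)^{-1/2}\,T^{1/4}=0.998\ldots\,T^{1/4}&(T\to\infty).
\end{cases}
\end{equation}
Both temperature laws of \cite{ak} thus appear as limits of a single rigorous lower bound.

The bound (\ref{explicit}) stays finite because it ignores the relaxation of the stress. This is measured by the viscosity
\[
\nu(\lambda)=\limsup_{L\to\infty}\frac1{TL}\int_0^\infty dt\,e^{-\lambda t}\sum_{x,y}\langle\hat f_x(t)\hat f_y(0)\rangle .
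\]
From now on we take $\phi_z=\psi((z+\frac12)/\ell)$ with $\ell$ large. Here $\psi$ is a fixed smooth even function, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Then $\|W_x\|^2\le C/\ell$, and $W_x$ involves only bonds at distance at least $\ell-1$ from $x$. Fix a small $\epsilon>0$ and a time $1\le\tau\le\ell^{1-2\epsilon}$, and set
\[
u_x=\frac1\tau\int_0^\tau dt\,\hat f_x(t),\qquad G_x=-\int_0^\tau dt\,\Big(1-\frac t\tau\Big)\hat f_x(t),
\]
so that $AG_x=\hat f_x-u_x$. Our test function is $F=F_0-\sum_xG_xW_x$ with its mean removed. It satisfies $AF=\sum_x(u_xW_x-G_xAW_x)$.

The functions $u_x,G_x$ are nearly local, by an argument going back to \cite{mppt}. Close the sites $|y-x|\le m$ into a smaller ring, where $\tau\le m^{1-\epsilon}$, and run it from the same initial data. Both flows preserve their Gibbs states. For every integer $q$, the bound $\sup_tr^{2q}\le r(0)^{2q}+\int dt\,|Ar^{2q}|$ shows that all these $|r_y|$ stay below $\rho=m^{\epsilon/2}$ up to time $\tau$, except with probability $C_qm\tau\rho^{-2q}$. When they do, we iterate $m$ times the integrated form of $\ddot r_y=f_{y+1}-2f_y+f_{y-1}$. The two values of $r_x(t)$ then differ by at most $2\rho(4\rho\tau)^{2m}/(2m)!$. By H\"older's inequality, the two versions of $u_x$ or $G_x$ differ in $L^4$ by less than any inverse power of $m$.

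We fix $m=\lceil\tau\ell^\epsilon\rceil$ and write the difference of the two versions as a telescoping sum over radii $m'\ge m$. Each term, with or without the factor $W_x$, has range at most $C(m'+\ell)$. The sum of its translates therefore has variance at most $CL(m'+\ell)$ times its mean square. We may thus use the local versions in $F$ and in $AF$, with an error in norm of at most $C_q\sqrt L\,\ell^{-q}$ for every $q$. The local $G_xW_x$ is orthogonal to $J$.

For the local version, ${\cal S}(k)=\sum_xe^{ikx}\langle u_0u_x\rangle$ is an even trigonometric polynomial of degree at most $2m$. It is bounded by $C$, since time averaging does not increase $\|\sum e^{ikx}\hat f_x\|$. The spectral theorem and $(2/\omega\tau)^2\sin^2(\omega\tau/2)\le C/(1+\omega^2\tau^2)$ bound its value at $k=0$. Bernstein's inequality $|{\cal S}''|\le Cm^2$ then gives
\[
{\cal S}(k)\le C\big[\nu(1/\tau)/\tau+m^2k^2+\ell^{-2}\big].
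\]
In the square of $\sum w_zu_xr_{x+z}$ no factor shares variables with more than one other, because $m\le\ell/8$. The average is thus a sum of two pairings. In Fourier space the crossed pairing is at most the direct one, by Cauchy--Schwarz, so $\|\sum u_xW_x\|^2\le CL\int dk\,|\hat w(k)|^2{\cal S}(k)$. The same argument applies to $G_xW_x$ and $G_xAW_x$, with ${\cal S}\le C\tau^2$. Since $\int|\hat w|^2\le C/\ell$ and $\int k^2|\hat w|^2\le C/\ell^3$, Eq.~(\ref{var}) becomes
\begin{equation}\label{trade}
\frac1{\kappa(\lambda)}\le C_\epsilon\Big[\lambda\ell+\frac1{\lambda\ell}\Big(\frac{\nu(1/\tau)}\tau+\frac{\tau^2}{\ell^{2-2\epsilon}}\Big)\Big].
\end{equation}

We first hold $\tau$ and $\lambda\ell$ fixed and let $\lambda\to0$. If $\nu(1/\tau)/\tau$ can be made arbitrarily small, so can the right side. Next, if $\nu\le C\lambda^{-a}$ with $0\le a<1$, we take $\tau=\lambda^{-1/(2-a)}$ and $\ell=\lambda^{-(3-a)/(4-2a)}$. For the Hamiltonian chain, as $\lambda\to0$, we obtain
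\begin{align}
\lambda\nu(\lambda)\to0\quad&\Longrightarrow\quad\kappa(\lambda)\to\infty,\label{ham1}\\
\nu(\lambda)\le C\lambda^{-a}\quad&\Longrightarrow\quad\lambda^b\kappa(\lambda)\to\infty\ \ \text{for all }b<\frac{1-a}{4-2a}.\label{ham2}
\end{align}
For $a=1/5$ the threshold is $2/9>1/5$. Hence, with no assumption and at every temperature,
\begin{equation}\label{ham3}
\limsup_{\lambda\to0}\ \lambda^{1/5}\,[\kappa(\lambda)+\nu(\lambda)]=\infty\qquad(\gamma=0).
\end{equation}
The hypothesis of (\ref{ham1}) says that $\hat f$ has no Drude weight. It can fail only if the chain has an extensive conserved quantity besides energy, momentum and length.

We now take $\gamma>0$, where the relaxation of the stress can be proved. Define the \emph{cost} of $U$ to be
\[
[U]^2=\inf_G\big\{\|G\|_+^2+\langle JG\rangle^2+\|U-AG\|_-^2\big\}.
\]
Its square root is a seminorm. Inserting $F=F_0-G$ in (\ref{var}) gives
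\begin{equation}\label{goal}
\kappa(L,\lambda)\ge\frac{cL}{\|F_0\|_+^2+[AF_0]^2}\qquad\text{provided }[AF_0]=o(L).
\end{equation}
We use three lengths, rounded up to integers:
\begin{equation}\label{scales}
\begin{array}{llll}
\text{ring, }L\ge c_s/\lambda:\quad&n=\lambda^{-1/2},\quad&\ell=\lambda^{-7/12},\quad&M=\lambda^{-5/6};\\[2pt]
\text{open chain, }\lambda\le L^{-2}:\quad&n=L,&\ell=L^{3/4},&M=2L .
\end{array}
\end{equation}
We assume $n$ is large. On the ring all three lengths are then much smaller than $L$, so left and right are unambiguous.

Four estimates will be used repeatedly. Recall that a function of independent variables is an orthogonal sum of components, one for each set of variables, with zero average over each variable of its set \cite{hoeffding}. We say that a function is \emph{anchored} at a variable if its average over that variable vanishes. A \emph{monomial} is a product of a bounded, nonzero number of centered functions of distinct variables, drawn from a fixed finite list. Monomials on different sets of variables are orthogonal.

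(a) Suppose the $U_i$ are anchored at distinct variables, and each of their components involves at most $C$ variables. Then $\|\sum U_i\|^2\le C\sum\|U_i\|^2$, because at most $C$ of the $U_i$ contribute to any one component. The same counting gives $\|G\|_+\le C\|G\|$ if $G$ is a polynomial of bounded degree in the momenta, since $\sigma_z-1$ annihilates the components containing neither $p_z$ nor $p_{z+1}$.

(b) Call $\xi$ \emph{$z$-odd} if $\sigma_z\xi=-\xi$. On the open chain, also call it $0$-odd or $L$-odd if it is anchored at $p_1$ or $p_L$. If each $\xi_z$ is $z$-odd, then
\[
\Big[\sum_z\xi_z\Big]^2\le\Big\|\sum_z\xi_z\Big\|_-^2\le C\sum_z\|\xi_z\|^2 .
\]
This follows by duality from $\langle\xi_zU\rangle=\frac12\langle\xi_z(1-\sigma_z)U\rangle$, and from the Gaussian Poincar\'e inequality at the ends. For $X=p$ or $\theta$, the product $(X_z-X_{z+1})B$ is $z$-odd whenever $B$ does not involve $p_z,p_{z+1}$. This includes $z=0$ and $z=L$.

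(c) Every centered $U$ satisfies $[U]\le Cn\|U\|$. On the ring we take $G=0$. On the open chain we use a construction familiar from hypocoercivity \cite{dms}. We claim that if $U$ depends only on the first $k$ particles, then
\begin{equation}\label{hypo}
U=AG+\sum_{z<k}\xi_z,\qquad\|G\|^2+\langle JG\rangle^2+\sum_z\|\xi_z\|^2\le Ck^2\|U\|^2 ,
\end{equation}
where $\xi_z$ is $z$-odd, $G$ is linear in the momenta, and both depend only on those particles. The case $k=L$ gives (c).

Suppose first that $U$ has zero average over the momenta. It is then a sum of $k$ orthogonal martingale differences, the $y$th anchored at $p_y$. Applying $\sigma_{y-1},\dots,\sigma_1$ in turn changes the $y$th by odd terms and ends with a $0$-odd term. This gives (\ref{hypo}) with $G=0$ and $\|\xi_z\|\le2\sqrt k\,\|U\|$.

It remains to treat $U=U(r)$. Solve $\sum_{x<k}(f_x\partial_x-T\partial_x^2)\chi=U$, where $\partial_x=\partial/\partial r_x$. This is possible because $V''\ge1$, and integration by parts gives $\|U\|^2\ge T^2\sum\|\partial_x\partial_y\chi\|^2+T\sum\|\partial_x\chi\|^2$. Put $\pi_x=p_1+\dots+p_x$, so that $A\pi_x=f_x$, and $G=\sum\pi_x\partial_x\chi$. Then
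\[
AG=U+\sum_y(p_{y+1}-p_y)\sum_x(\pi_x-\delta_{xy}p_x)\,\partial_x\partial_y\chi+\sum_x(p_xp_{x+1}-\theta_x)\,\partial_x^2\chi .
\]
The $y$th term of the first sum is $y$-odd. The last sum has norm at most $C\|U\|$ and falls under the previous case. Finally $\langle JG\rangle=-T^2\sum_{y<x}\langle\partial_x\partial_y\chi\rangle$. Cauchy--Schwarz and $\|\pi_x\|^2\le kT$ now give (\ref{hypo}).

(d) Let $U=\sum_i\alpha_iX_{y_i}B_i$, with $X=p$ or $\theta$. Assume the $B_i$ are monomials, each set of variables occurs at most $C$ times among them, and all momenta in $B_i$ lie to the left of $y_i$. Then $[U]^2\le Cn\sum\alpha_i^2$, and likewise with left and right interchanged. To see this, write
\[
X_y=\sum_{k=0}^{n-1}\Big(1-\frac{k+1}n\Big)(X_{y+k}-X_{y+k+1})+\frac1n\sum_{k=0}^{n-1}X_{y+k}.
\]
We apply (b) to the first part. The second contributes a function of square norm at most $Cn^{-1}\sum\alpha_i^2$, to which we apply (c). On the ring no $G$ is needed, so in particular $\|J\|_-^2\le CnL$.

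Apart from uses of (c), every $G$ below has, in each of its components, two variables at least $\ell/2$ apart. Such a $G$ is orthogonal to $J$.

The first task is to simplify the stress in (\ref{AF}). For a fixed local function $u$ with translates $u_x$, we write $u\sim0$ if
\begin{equation}\label{sim}
\Big[\sum_xu_xW_x\Big]^2\le\frac{CL}\ell\Big(\log^4n+\frac{n^2}{\ell^2}\Big),
\end{equation}
and $u\sim u'$ if $u-u'\sim0$. On the open chain the sum omits the ten sites nearest each end. By (b), a $z$-odd $u$ satisfies $u\sim0$, so momenta can be permuted freely. Also $AG\sim0$ for a fixed centered local $G$. This follows from (a), (b) and
\begin{equation}\label{leib}
(AG_x)W_x=A(G_xW_x)-\sum_zw_{z-x}(p_{z+1}-p_z)G_x .
\end{equation}
For centered $u$, the omitted sites can be restored at cost $C/\ell$, by (\ref{leib}) and (\ref{hypo}) with bounded $k$, or its mirror image.

We next show that $aX_sY_t\sim0$ in two cases:
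\begin{itemize}
\item[(i)] $X,Y\in\{p,\theta\}$, $s<t$, and $a$ is a monomial whose momenta, if any, lie strictly between $s$ and $t$;
\item[(ii)] $X_s\in\{f_{-1},\theta_{-1}\}$, $Y_t\in\{f_1,\theta_2\}$, and $a=a(r_0)$ is centered.
\end{itemize}
We spread the two outer factors by repeated doubling, as in the second order Boltzmann--Gibbs principle \cite{gj,ho}. Let $X^{(m)}=m^{-1}\sum_{k=0}^{m-1}X_{s-k}$ and $Y^{(m)}=m^{-1}\sum_{k=0}^{m-1}Y_{t+k}$. For $m=1,2,4,\dots$ we replace first $Y^{(m)}$ by $Y^{(2m)}$, and then $X^{(m)}$ by $X^{(2m)}$. The two steps are estimated in the same way, so we treat the first. Its error is the sum of the translates of
\begin{equation}\label{step}
B\,(Y^{(m)}-Y^{(2m)})=B\sum_{k=0}^{2m-2}b_k(Y_{t+k}-Y_{t+k+1}),\qquad B=W_0\,a\,X^{(m)},\qquad0\le b_k\le\tfrac12 .
\end{equation}
Here $B$ is anchored at a variable of $a$, and $\|B\|^2\le C/(m\ell)$. If $Y=p$ or $\theta$, the terms are odd, and (a) and (b) bound the cost by $CL/\ell$. In case (i) we continue until $m\ge n$, when the remainder costs at most $CL/\ell$ by (a) and (c). The total cost in case (i) is thus at most $C(L/\ell)\log^2n$. This holds uniformly in $s,t$ and in the positions of the factors of $a$, as long as these lie within $\ell/2$ of the origin.

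In case (ii) we stop at the scale $m\in(\ell/8,\ell/4]$, where the remainder costs at most $Cn^2L/\ell^3$. For $Y=f$, the error (\ref{step}) equals $-A(B\Pi)+\Pi\,AB$, with $\Pi=\sum b_kp_{t+k+1}$. As $\|\Pi\|^2\le Cm$, the first term costs at most $CL/\ell$ by (a). In the second term, $A$ acting on a function of $r_z$ produces a factor $p_{z+1}-p_z$. If $X=\theta$ we also use
\[
A\theta^{(m)}=\frac2m\Big(p_{-1}f_{-1}-p_{-m}f_{-m-1}-\sum_{z=-m}^{-2}f_z(p_{z+1}-p_z)\Big).
\]
Every resulting term with a factor $p_{z+1}-p_z$ is $z$-odd, since its other factors do not involve these momenta. All of them remain anchored at $r_0$, except the single term in which $a$ is differentiated, and that term needs only (b). Their square norms add up to at most $C/\ell$, so they cost at most $CL/\ell$. The two end terms, multiplied by $a\Pi$, form a combination of terms of type (i) whose coefficients have bounded absolute sum. Each step therefore costs at most $C(L/\ell)\log^2n$. There are $O(\log n)$ steps, which proves (\ref{sim}) in case (ii).

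These rules reduce the stress to a single term. For a centered $h(r)$, let
\[
g(r)=\frac1T\,e^{V(r)/T}\int_r^\infty dr'\,h(r')\,e^{-V(r')/T},
\]
which solves Stein's equation $gf-Tg'=h$ \cite{stein}. It inherits from $h$ smoothness and polynomial bounds on all derivatives, and it has the opposite parity. Integration by parts gives $T\langle g\rangle=\langle rh\rangle$ and $T^2\langle g'\rangle=\langle Vh\rangle$. From (\ref{eom}),
\begin{align}
h_0&=-A(g_0p_1)+g_0f_1+g_0'\theta_1-g_0'p_0p_1,\label{right}\\
h_0&=A(g_0p_0)+g_0f_{-1}+g_0'\theta_0-g_0'p_0p_1.\label{left}
\end{align}
Multiply (\ref{left}) by $Y=f_1$ or $Y=\theta_2$. The first term is equivalent to $-g_0p_0AY$, which is $1$-odd for $Y=f_1$ and a sum of terms of type (i) for $Y=\theta_2$. The last term is also covered by (i). In the middle terms, (ii) allows us to replace $g$ and $g'$ by their means, after moving $\theta_0$ to $\theta_{-1}$. Hence
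\begin{equation}\label{reduce}
h_0f_1\sim\langle g'\rangle\,\theta_0f_1\quad(h\text{ even}),\qquad
h_0\theta_2\sim\langle g\rangle\,f_{-1}\theta_2\quad(h\text{ odd}).
\end{equation}
Moreover, all products $\theta_sf_t$ are equivalent. Permutations change $s$ at will, and for $s\ne t$,
\[
\theta_s(f_t-f_{t-1})=A(\theta_sp_t)-2p_sp_t(f_s-f_{s-1})\sim0 .
\]

Now take $h=\hat f$ in (\ref{right}). Its $g$ is even and centered, and $g'$ is odd, so $\hat f_0\sim g_0f_1+g_0'\theta_2$. By (\ref{reduce}) this is equivalent to a multiple of $\theta_0f_1$. Equation (\ref{reduce}) also gives $e_0f_1\sim C_V\theta_0f_1$, where $C_V=\frac12+(\langle V^2\rangle-\langle V\rangle^2)/T^2>0$. It follows that
\begin{equation}\label{near}
\hat f_0\sim\text{const}\cdot e_0f_1 .
\end{equation}
What remains is the scattering of sound by fluctuations of the energy.

To estimate this scattering, we attach to each energy a pair of waves on opposite sides of it. Let $\omega(s)=\psi'(s/\ell)/(2\ell)$ and $\bar y=y-\frac12$, and define
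\begin{equation}\label{kernel}
\begin{gathered}
K(y,z)=\frac{\sgn\bar y-\sgn z}2\,\big\{\omega(z-\bar y)+\omega(z+\bar y)\big\}\,\psi\Big(\frac{\bar y-z}M\Big),\\
Q_x=\sum_{y,z}K(y,z)\,p_{x+y}r_{x+z},\qquad G_1=\sum_xe_{x-1}Q_x .
\end{gathered}
\end{equation}
The kernel is $O(1/\ell)$. It is supported on $O(M\ell)$ pairs, all with $|\bar y-z|\ge\ell$ and $|\bar y+z|\le2\ell$. The braces vanish at $z=0$, since $\omega$ is odd. By (\ref{eom}),
\[
AG_1=\sum_xe_{x-1}AQ_x+\sum_xj_{x-1}(Q_{x+1}-Q_x).
\]

Let $d(s)=\omega(s+\frac12)-\omega(s-\frac12)$, which is even and $O(\ell^{-2})$. Apart from terms at the ends of the open chain, the coefficient of $p_{x+y}p_{x+z}$ in $AQ_x$ is
\[
K(y,z-1)-K(y,z)=-\frac{\sgn\bar y-\sgn\bar z}2\,\big\{d(\bar z-\bar y)+d(\bar z+\bar y)\big\}\,\psi\Big(\frac{y-z}M\Big)+O\Big(\frac1{M\ell}\Big).
\]
The main term is antisymmetric in $y,z$ and drops out. The coefficient of $f_{x+y}r_{x+z}$ is $K(y,z)-K(y+1,z)$. For $y=0$ it equals $-\omega(z-\frac12)-\omega(z+\frac12)=-w_{z+1}+O(\ell^{-2})$. For $y\ne0$ it equals $D(y,z)+O(1/(M\ell))$, where
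\[
D(y,z)=\frac{\sgn y-\sgn z}2\,\big\{d(z-y)-d(z+y)\big\}\,\psi\Big(\frac{y-z}M\Big).
\]
Since $D$ is antisymmetric, $f$ may be replaced by $\hat f$ in this term. The errors $O(1/(M\ell))$ come from the cutoff. They are absent on the open chain, where the cutoff equals $1$.

The kernel of $Q_{x+1}-Q_x$ is $K(y-1,z-1)-K(y,z)=-\delta_{y1}w_{z+1}+K'(y,z)$, with $K'=O(\ell^{-2})$ on $O(M\ell)$ pairs. Collecting terms,
\begin{equation}\label{far}
\begin{split}
\sum_xe_xf_{x+1}W_x={}&-AG_1-\sum_xj_xp_{x+2}W_x+R+R_b\\
&+\sum_{x,y,z}K'(y,z)\,j_{x-1}p_{x+y}r_{x+z}+\sum_{x,y,z}D(y,z)\,e_{x-1}\hat f_{x+y}r_{x+z},
\end{split}
\end{equation}
where $R$ contains the errors in $AQ_x$. The end term, present only on the open chain, is
\[
R_b=\sum_{x,y}e_{x-1}p_{x+y}\big\{K(y,L-x)\,p_L-K(y,-x)\,p_1\big\}.
\]

We first estimate the terms on the upper line of (\ref{far}). Coinciding variables in $G_1$, $R$ or $R_b$ produce only odd one-variable functions such as $\theta p$, so these are sums of monomials. We have $\lambda\|G_1\|^2\le C\lambda LM/\ell\le CL/\ell$. An exchange acting on $G_1$ shifts either the kinetic part of $e$ or the momentum in $Q$. It thus produces one of the differences $K(y-1,z-1)-K(y,z)$ or $K(y,z)-K(y+1,z)$, whose squares sum to at most $C(\ell^{-1}+M\ell^{-3})\le C/\ell$. For the thermostats, the squares of the coefficients of the terms containing $p_1$ or $p_L$ sum to at most $CL/\ell$. Hence $[AG_1]^2\le\|G_1\|_+^2\le CL/\ell$.

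Next, $j_0p_2\sim0$ by (i), and $[R_b]^2\le CL/\ell$ by (b). By (c), $[R]^2\le Cn^2L\{\ell^{-3}+(M\ell)^{-1}\}$, with the last term present only on the ring.

In the $K'$ sum, the terms with $y=0$ or $z=-1$ have total square norm at most $CL/\ell^3$, and we apply (c). In the others we apply (d) to the momentum $p_x$ of $j_{x-1}=-p_xf_{x-1}$, moving it away from $p_{x+y}$. They cost at most $CnLM/\ell^3$.

In the $D$ sum, $D$ vanishes at $y=0$ and at $z=0$, and its increments under a common shift of $y$ and $z$ are $O(\ell^{-3})$. The terms with $|y|\le4$ or $|z|\le4$ therefore have coefficients $O(\ell^{-3})$. We remove them by (c), which preserves the bound on the increments. The two signs of $y$ are treated alike, so we take $y>0$. In absolute labels we are left with $\sum E_{xyz}\,e_x\hat f_yr_z$, where $z+4\le x\le y-4$ and
\[
\sum E_{xyz}^2\le CLM/\ell^3,\qquad\sum(E_{x+1,yz}-E_{xyz})^2\le CLM/\ell^5 .
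\]
Let $g$ belong to $\hat f$, and let $\Pi_y=\sum_{k=1}^n(1-\frac{k-1}n)p_{y+k}$. As in (\ref{right}),
\[
\hat f_y=-A(g_y\Pi_y)+\frac{g_y}n\sum_{k=1}^nf_{y+k}+g_y'(p_{y+1}-p_y)(\Pi_y-p_{y+1})+g_y'(\theta_{y+1}-p_yp_{y+1}).
\]
Both $g$ and $g'$ are centered. After multiplying by $E_{xyz}e_xr_z$ and summing, the last three terms cost at most $Cn\sum E^2$, by (c), (b) and (d) respectively. The first gives $-AG_2$, where $G_2=\sum E_{xyz}\,g_y\Pi_ye_xr_z$ satisfies $\|G_2\|_+^2\le Cn\sum E^2$, together with
\[
\sum E_{xyz}\,g_y\Pi_ye_x(p_{z+1}-p_z)+\sum(E_{x+1,yz}-E_{xyz})\,g_y\Pi_y\,j_xr_z .
\]
The first of these sums costs at most $Cn\sum E^2$ by (b). In the second we move the momentum of $j_x$ to the left by (d), at a cost of at most $Cn^2LM/\ell^5$. Since $n\le\ell^2$, each of these costs is at most $CnLM/\ell^3$.

We can now combine (\ref{sim}), (\ref{near}) and (\ref{far}):
\begin{equation}\label{total}
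\Big[\sum_x\hat f_xW_x\Big]^2\le\frac{CL}\ell\Big(\log^4n+\frac{n^2}{\ell^2}+\frac{nM}{\ell^2}+\frac{n^2}M\Big),
\end{equation}
where the last term is absent on the open chain. On the ring, the choice (\ref{scales}) makes the parenthesis $O(\lambda^{-1/6})$, and $\|F_0\|_+^2\le CL(\lambda\ell+1/\ell)$. Both terms in the denominator of (\ref{goal}) are then $O(L\lambda^{5/12})$. Together with $\|J\|_-^2\le CnL$ this gives our main result. \emph{For every $T>0$ and $\gamma>0$, all small $\lambda$ and all rings with $L\ge c_s/\lambda$,}
\begin{equation}\label{main}
c\,\lambda^{-5/12}\le\kappa(L,\lambda)\le C\lambda^{-1/2};\qquad\text{in particular}\qquad cL^{5/12}\le\kappa(L,c_s/L)\le CL^{1/2}.
\end{equation}
The upper bound is the analogue of that in \cite{bbo}. The lower bound is new, and it holds also when $L\to\infty$ is taken first.

On the open chain, $\|F_0\|_+^2\le C(\ell+L/\ell)$. The braces in (\ref{AF}) cost at most $C\ell$ by (b), once $T$ is subtracted from each of the two terms. The right side of (\ref{total}) is $O(L^3/\ell^3)$. With $\ell=L^{3/4}$, Eq.~(\ref{goal}) gives $\kappa(L,\lambda)\ge cL^{1/4}$, uniformly in $\lambda\le L^{-2}$.

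The limit $\lambda\to0$ exists. Indeed, for centered $U$, applying (\ref{hypo}) to $\Psi=(\lambda-{\cal L})^{-1}U$ and pairing with $\Psi$ gives $\|\Psi\|\le CL(\|U\|+\|\Psi\|_+)$. Since $\|\Psi\|_+^2\le\|U\|\,\|\Psi\|$, the resolvent on centered functions is bounded by $CL^2$, uniformly in $\lambda$. Thus, \emph{for all $T,\gamma,\gamma_b>0$ and large $L$, the thermostatted chain obeys}
\begin{equation}\label{open}
\kappa(L,0)\ge cL^{1/4}.
\end{equation}

To obtain the boundary jumps, set the thermostats to $T\pm\Delta T/2$ and work to first order in $\Delta T$, as in \cite{kdn}. The response of a centered observable $U$ is
\[
\frac{\gamma_b\Delta T}{2T^2}\,\big\langle(\theta_1-\theta_L)(-{\cal L})^{-1}U\big\rangle .
\]
Let ${\cal E}=\sum_x(x-\frac{L+1}2)e_x$ and $L'=L-1+\gamma/\gamma_b$. Then $(S-A){\cal E}=-J+\frac12\gamma_bL'(\theta_1-\theta_L)$ and $\langle{\cal E}J\rangle=0$, so the response of $J$ is $(L/L')\kappa(L,0)\Delta T$. Let $\delta T$ be the jump between a thermostat and the kinetic temperature of its end particle. The heat flow is $\gamma_b\delta T$, and it is the same across each of the $L-1$ bonds. Summed over the bonds, it equals the response of $J$ plus the collisional part $\frac\gamma2(\Delta T-2\delta T)$. Hence
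\begin{equation}\label{jump}
\frac{\delta T}{\Delta T}=\frac1{\gamma_bL'}\Big(\frac L{L'}\,\kappa(L,0)+\frac\gamma2\Big)\ \ge\ cL^{-3/4}.
\end{equation}
In \cite{ak} the jump is written as the gradient times a length of the order of the mean free path. The mean gradient is at most $\Delta T/(L-1)$, so the length defined by it grows at least as $L^{1/4}$.

We have shown that the FPU $\beta$ chain with any positive rate of momentum exchange has no bulk conductivity, either in the Green--Kubo sense or between thermostats. Its Green--Kubo exponent lies between $5/12$ and $1/2$, so that among the proposed values only $1/2$ survives. If the Hamiltonian chain does have the exponent $2/5$, that value is destroyed by arbitrarily rare collisions and cannot follow from the conservation laws and the symmetry of $V$ alone. We do not expect $5/12$ or $1/4$ to be sharp, and our constants are not uniform as $\gamma\to0$. For $\gamma=0$, the case simulated in \cite{ak}, our results concern the Green--Kubo conductivity only. There (\ref{explicit}), (\ref{temp}) and (\ref{ham3}) are unconditional, while the divergence of $\kappa$ by itself still requires that the nonlinear stress have no Drude weight.

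\end{document}
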